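\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\BB{\mathcal B}
\newcommand\NN{\mathcal N}
\newcommand\Ga{\Gamma}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\ep{\varepsilon}
\newcommand\om{\omega}
\newcommand\ph{\varphi}
\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }{\thmnumber{(#2)}\thmname{ #1}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }{\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{imp}[equation]{}

\begin{document}
\title[Lamplighters and a universal Martin boundary]{Lamplighters over $\Z^d$, random traps,\\ and a universal Martin boundary}
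\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the positive harmonic functions of the standard random walks on the lamplighter group $\Z_q\wr\Z^d$, for all $q\ge2$ and $d\ge2$. We prove that they are universal: every metrizable Choquet simplex occurs as a closed face of the simplex of normalized positive harmonic functions, and all these faces can be found over one limit configuration of the lamps. In particular, the Martin boundary contains the Hilbert cube, and the minimal Martin boundary contains a closed copy of every Polish space.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that every site of $\Z^d$ carries a lamp with $q$ states, and that a lamplighter moves from site to site, now and then resetting the lamp beside him at random. His position and the states of the lamps together perform a random walk on the wreath product $\Z_q\wr\Z^d$. A positive harmonic function conditions this walk on its behaviour in the remote future, and a \emph{minimal} one leaves nothing about that future undecided. The obvious thing to decide is the state in which each lamp is finally left. We ask how much else there is.

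For \emph{bounded} harmonic functions there is nothing else. They are constant when $d\le2$ ({\sc Kaimanovich and Vershik} \cite{KV}), and they are functions of the limit configuration when $d\ge3$ ({\sc Erschler} \cite{Ers} for $d\ge5$, {\sc Lyons and Peres} \cite{LP} for $d\ge3$). For \emph{positive} harmonic functions and $d=1$, {\sc Woess} \cite{Woe} found a similar answer for the ``switch-walk-switch'' walk: a non-constant minimal harmonic function is given by the limit configuration and one of the two ends of $\Z$. {\sc Brofferio and Woess} \cite{BW1}, \cite{BW2} went on to the full Martin compactification and to a wider class of walks over $\Z$. For $d\ge2$, non-constant positive harmonic functions exist, as on every group of exponential growth ({\sc Amir and Kozma} \cite{AK}), but we know of no description of them. In the classical cases, such as lattices ({\sc Ney and Spitzer} \cite{NS}) and hyperbolic groups ({\sc Ancona} \cite{Anc}), the Martin boundary is a finite-dimensional geometric object.

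We show that for $d\ge2$ there is no description of this kind. The positive harmonic functions with one suitable limit configuration already contain, as a closed face, a copy of every metrizable Choquet simplex. Thus the problem of finding the minimal harmonic functions of $\Z_2\wr\Z^2$ contains the same problem for every irreducible Markov chain with finite range, although this group has no non-constant bounded harmonic functions. To our knowledge, these are also the first finite range random walks on groups whose Martin boundary is shown to be infinite-dimensional.

The reason is that a lamplighter who must light prescribed lamps has to solve a travelling salesman problem; for word lengths this goes back to {\sc Parry} \cite{Par}. We arrange the lamps in large islands. Moving on an island costs almost nothing, while crossing the water between islands is exponentially expensive. The islands can be placed so that the direction in which the lamplighter leaves them dictates, by a rule of our choice, the direction in which he approached them. We then compose such rules on larger and larger scales.

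\medskip

The paper is organized as follows.

Section \ref{walks} introduces the walks and their limit configurations, and ends with the main result (Theorem \ref{main}).

In Section \ref{traps} we rewrite the Green kernel in terms of a walk among random traps, and estimate the cost of crossing them.

In Section \ref{sphere} we construct a sphere of minimal harmonic functions over each finitely supported configuration (Theorem \ref{sphere-thm}).

Section \ref{islands} contains the central step, the analysis of a ring of islands (Proposition \ref{ring}).

In Section \ref{proof} we deduce Theorem \ref{main}, and Section \ref{final} collects some remarks and questions.

\section{Lamplighter walks and limit configurations}\label{walks}

Fix $q,d\ge2$. The group $\Ga=\Z_q\wr\Z^d$ consists of all pairs $g=(\eta,x)$, where $x\in\Z^d$ and $\eta:\Z^d\to\Z_q$ is finitely supported. Its identity is $o=(0,0)$. A lamp is \emph{lit} if its state is not $0$. We write $|x|$ for the maximum norm and $Q(x,r)=\{y\in\Z^d:|y-x|\le r\}$. The letters $c$ and $C$ stand for positive constants whose values may change.

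\begin{imp}\label{model} {\bf The random walks.}
A \emph{step} is a pair $(i,u)$ with $i\in\{0,1\}$ and $u\in\{0,\pm e_1,\dots,\pm e_d\}$. Fix a probability distribution on the steps which is invariant under permutations and sign changes of the coordinates of $u$, and under which both $[i=1]$ and $[u\ne0]$ have positive probability. In the state $(\eta,x)$, the lamplighter draws a step. If $i=1$ he \emph{marks} $x$, that is, he replaces $\eta(x)$ with a uniform element of $\Z_q$. Then he moves to $x+u$. This defines an irreducible random walk $Z_n=(\eta_n,X_n)$ on $\Ga$, with transition matrix $P$. The two standard walks are covered as follows.

(a) Let $i=1$ always, and let $u$ be a uniform unit vector. Then $P=SW$, where $S$ randomizes the current lamp and $W$ moves. Since $S^2=S$, the equations $SWh=h$ and $SWSh=h$ are equivalent. So $P$ has the same harmonic functions as the \emph{switch-walk-switch} walk $SWS$.

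(b) Give probability $1/(2d+q)$ to each $(0,\pm e_j)$ and $q/(2d+q)$ to $(1,0)$. Apart from holding, this is the \emph{walk or switch} model, that is, simple random walk on the usual Cayley graph of $\Ga$. Holding does not affect harmonic functions.
\end{imp}

\begin{imp} {\bf Positive harmonic functions.}
For the following facts, see \cite[\S24]{Wbook} and \cite{Phe}. The set
$$
\BB=\{h>0: Ph=h,\ h(o)=1\}
$$
with pointwise convergence is a compact metrizable Choquet simplex. Its extreme points are the \emph{minimal harmonic functions}; they form the \emph{minimal Martin boundary}. Let $G(g,g')$ be the Green kernel, $F(g,g')$ the probability of ever reaching $g'$ from $g$, and $K(g,g')=G(g,g')/G(o,g')$. The \emph{Martin boundary} is the set of all limits of $K(\cdot,g')$ as $g'\to\infty$. It is a closed subset of $\BB$ which contains all minimal harmonic functions.

A positive superharmonic function $u$ satisfies the Harnack inequality $u(g)\ge F(g,g')u(g')$. The \emph{$u$-process} is obtained by multiplying the probability of each transition from $g$ to $g'$ by $u(g')/u(g)$. Its non-zero transition probabilities are bounded below, uniformly in $u$. If $u$ is minimal harmonic, every shift-invariant event has probability $0$ or $1$ for the $u$-process, the same for all starting points.

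We metrize pointwise convergence of normalized positive superharmonic functions by a norm $\|u\|=\sum_g a_g|u(g)|$ with sufficiently small weights $a_g>0$.
\end{imp}

We say that $h\in\BB$ has \emph{limit configuration} $\xi:\Z^d\to\Z_q$ if $\eta_n\to\xi$ pointwise, almost surely for the $h$-process. The support of $\xi$ may be infinite.

\begin{pro}\label{limit}
Every non-constant minimal harmonic function $h$ has a limit configuration, and it depends continuously on $h$.
\end{pro}

\begin{proof}
For a site $y$, let $b_y(g)$ be $h(g)$ times the probability that the $h$-process started at $g$ never marks $y$. By stopping just after the first mark at $y$, we see that $(h-b_y)(\eta,x)$ does not depend on $\eta(y)$.

If some site is visited infinitely often, then almost surely every site is marked, and all $b_y$ vanish. Then $h$ is a positive harmonic function of $x$ alone, hence constant. So each site is visited finitely often, and $\eta_n$ converges to some $\xi$, which is deterministic by minimality.

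Now $b_y\not\equiv0$, while $b_y(\eta,x)=0$ unless $\eta(y)=\xi(y)$. Thus, as a function of $\eta(y)$ alone, $h$ is always maximal at $\xi(y)$, and strictly so for some choice of the other variables. This strict inequality persists for nearby functions, and continuity follows.
\end{proof}

A \emph{Poulsen simplex} is a metrizable Choquet simplex with more than one point whose extreme points are dense. {\sc Lindenstrauss, Olsen and Sternfeld} \cite{LOS} proved that it is unique up to affine homeomorphism, that its extreme points form a space homeomorphic to $\ell^2$, and that every metrizable Choquet simplex is affinely homeomorphic to one of its closed faces. Here is our main result.

\begin{thm}\label{main}
Let $q,d\ge2$, and let $P$ be as in {\rm(\ref{model})}. Then $\BB$ has a closed face which is a Poulsen simplex, and all functions in this face have the same limit configuration.
\end{thm}

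\begin{cor}\label{main-cor}
For switch-walk-switch and for walk or switch on $\Z_q\wr\Z^d$, where $q,d\ge2$, the following hold.

{\rm(a)} Every metrizable Choquet simplex is affinely homeomorphic to a closed face of $\BB$. This applies in particular to the normalized positive harmonic functions of any irreducible Markov chain with finite range.

{\rm(b)} The minimal Martin boundary contains a closed copy of every Polish space.

{\rm(c)} The Martin boundary contains the Hilbert cube, and hence every compact metric space.
\end{cor}

\begin{proof}
Let $\Delta$ be the face of the theorem. Part (a) follows from \cite{LOS}. The extreme points of $\Delta$ form a closed subset of the minimal Martin boundary, homeomorphic to $\ell^2$, and every Polish space is homeomorphic to a closed subset of $\ell^2$. The Martin boundary contains their closure $\Delta$, which contains every compact metric space by (a).
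\end{proof}

\section{Basic results about paths and traps}\label{traps}

A \emph{path} $\ga$ consists of a starting site and a finite sequence of steps. Let $p(\ga)$ be the product of the probabilities of its steps, $M(\ga)$ the set of sites that it marks, and $w(\ga)=p(\ga)q^{-|M(\ga)|}$. After $\ga$, the lamps in $M(\ga)$ are uniform and the others are unchanged. Hence
\begin{equation}\label{green}
G\bigl((\eta,x),(\xi,z)\bigr)=\sum\bigl\{w(\ga):\ \ga\text{ from $x$ to $z$},\ M(\ga)\supset\{\eta\ne\xi\}\bigr\}.
\end{equation}
We abbreviate $G(x)=G(o,(0,x))$ and $F(x)=F(o,(0,x))$.

Declare each site, independently, to be a \emph{trap} with probability $1-1/q\ge1/2$. We write $\om$ for the set of traps and $\PP$, $\EE$ for probability and expectation with respect to it. The walk $(X_n)$ is \emph{killed} when it marks a trap. Put $p_\om(\ga)=p(\ga)$ if $M(\ga)$ contains no trap, and $p_\om(\ga)=0$ otherwise. Then $w(\ga)=\EE\,p_\om(\ga)$, and $p_\om$ is multiplicative under concatenation. The \emph{weight} of a set of paths will mean the sum of $p_\om$ over it. This link between lamplighters and traps is well known; see {\sc Varopoulos} \cite{Var} and {\sc Lehner, Neuhauser and Woess} \cite{LNW}.

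\begin{imp}\label{srw} {\bf Simple random walk.}
The walk $(X_n)$ is a possibly lazy simple random walk. We use the following standard facts; see for example \cite{LL}.

(a) In a cube of side $s\ge2$, it goes from any site to any other before leaving the cube with probability at least $s^{-C}$. The exit time exceeds $t$ with probability at most $2e^{-ct/s^2}$.

(b) From any site of a cube of side $s$, it hits any given quarter of the sites of that cube before moving distance $3s$ with probability at least $c$.

(c) By (a), if the walk is stopped or trapped at some site within distance $\rho\ge2$ of $y$, then its expected number of visits to $y$ is at most $\rho^C$, for every starting point.
\end{imp}

Let $B$ be the set of sites in a convex set, and $z\notin B$. Let $G^B_\om(z)$ be the expected number of visits to $z$ of the walk which starts at $z$ and is killed only by the traps outside $B$. It bounds the weight of all paths from any given site to $z$, and it is independent of the traps in $B$. Applying (c) to the nearest trap outside $B$, we get
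\begin{equation}\label{returns}
\EE\,G^B_\om(z)\le C.
\end{equation}
In particular, $G$ is finite.

Let $U_r(x)$ be the weight of the paths which start at $x$ and stop on first reaching distance $r$ from $x$. It depends only on the traps in $Q(x,r)$.

\begin{lem}\label{crossing}
There are $c>0$ and $s_0$ such that for all integers $s\ge s_0$ and $r\ge s_0s$,
$$
\PP\bigl[U_r(x)>e^{-cr/s}\bigr]\le e^{-cs^{d-1}r}.
$$
\end{lem}

\begin{proof}
Tile $\Z^d$ with cubes of side $s$, and call a tile good if at least a quarter of its sites are traps. A tile is bad with probability at most $e^{-s^d/8}$. Let $m=\lfloor r/s\rfloor$. At most $C^m$ connected sets of $m$ tiles contain the tile of $x$. Outside an event of probability $(2C)^me^{-s^dm/16}$, each of them has at least $m/2$ good tiles. Then every path from $x$ to distance $r$ visits at least $m/2$ good tiles.

Start a trial when the walk is in a good tile, end it when the walk has moved distance $3s$, and repeat. A trial meets boundedly many tiles, so such a path completes at least $cm-1$ trials. By (\ref{srw})(b), each trial is survived with conditional probability at most $1-c$.
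\end{proof}

Since $d\ge2$, a large fixed $s$ gives the following: for every $C_0$ there is $\ep>0$ such that
\begin{equation}\label{extra}
\PP\bigl[U_r(x)>e^{-\ep r}\bigr]\le e^{-C_0r}\quad\text{for all large }r.
\end{equation}

We have $F(x+y)\ge F(x)F(y)$ and $F(x)\ge e^{-C|x|}$. By (\ref{returns}) and (\ref{extra}), also $G(x)\le C\,\EE\,U_{|x|}(0)\le Ce^{-c|x|}$. Subadditivity therefore yields a norm $\tau$ on $\R^d$ with
\begin{equation}\label{norm}
F(x)\le e^{-\tau(x)},\qquad F(x)=e^{-\tau(x)+o(|x|)},\qquad G(x)=G(0)F(x).
\end{equation}
This is the annealed Lyapunov norm of the trap model; compare {\sc Sznitman} \cite{Szn}. It is invariant under the symmetries of the lattice, so replacing some coordinates of a vector by $0$ does not increase it. Let
$$
\Sigma=\bigl\{\theta\in\R^d:\ \max\nolimits_{\tau(v)=1}\theta\cdot v=1\bigr\}
$$
be the unit sphere of the dual norm.

\section{A sphere of minimal harmonic functions}\label{sphere}

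Call the states $(0,x)$ \emph{clean}. Let $\kappa(x)$ be the probability that the first return to a clean state, starting from $o$, occurs at $(0,x)$. It is positive for every $x$, since the lamplighter can keep some lamp lit until his last step. For $\theta\in\Sigma$ put $\kappa_\theta(x)=\kappa(x)e^{\theta\cdot x}$. We have $G=\sum_n\kappa^{*n}$, and $\sum_xG(x)e^{t\theta\cdot x}<\infty$ for $0<t<1$. So the mass of $\kappa_\theta$ is at most $1$.

Let $T\ge0$ be the first time at which $Z_n$ is clean, and define
$$
h_\theta(g)=\mathrm E_g\bigl[e^{\theta\cdot X_T};\,T<\infty\bigr].
$$
This is the smallest positive superharmonic function with $h_\theta(0,x)=e^{\theta\cdot x}$. It is harmonic if and only if $\kappa_\theta$ has mass $1$.

To see that the mass is $1$, we need to know that a walk conditioned to cross the traps rarely comes back to old sites. Much finer results of this kind are due to {\sc Ioffe and Velenik} \cite{IV}. We give a direct proof of the form that we need.

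For a path from $0$, let $\sigma_k$ be the first time when $|X_n|=k$. A time $t$ is a \emph{$D$-cut time} if no site at distance more than $D$ from $X_t$ is visited both before and after $t$. The path is \emph{tangled} (with respect to $r$ and $D$) if at least $r/2$ of the times $\sigma_1,\dots,\sigma_r$ are not $D$-cut times.

\begin{lem}\label{cut}
For every $C_0$ there are $D$ and $c>0$ such that the following holds for all large $r$. Let $B\supset Q(0,r)$ be finite, and let $\mathcal P$ be the set of paths from $0$ stopped on leaving $B$. Then
$$
w\bigl(\{\ga\in\mathcal P:\ga\text{ is tangled}\}\bigr)\le e^{-cr}w(\mathcal P)+e^{-C_0r}.
$$
\end{lem}

\begin{proof}
Each new site is marked at once with a fixed probability, and then contributes a factor $1/q$ to $w$. So for a suitable $C_1$, the paths in $\mathcal P$ that visit more than $C_1r$ sites contribute at most $e^{-C_0r}/2$. We discard them.

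For a visited site $y$, let $\rho(y)$ be the largest distance from $y$ reached by the loop between the first and the last visit to $y$. If $\sigma_k$ is not a $D$-cut time, then $X_{\sigma_k}$ lies in a cube $Q(y,\rho(y))$ with $\rho(y)>D$. By Vitali's lemma, there are disjoint cubes $Q(y_j,\rho_j)$ among these whose triples cover them all. A triple contains at most $7\rho_j$ of the points $X_{\sigma_k}$. Hence $\sum_j\rho_j\ge r/14$ for a tangled path.

Take a large $C_2$, and let $\ep$ correspond to it in (\ref{extra}). Call $Q(y,\rho)$ \emph{poor} if $U_\rho(y)>e^{-\ep\rho}$. Consider the event that there are disjoint poor cubes, with radii exceeding $D$ and adding up to at least $r/28$, whose centres lie in a connected set of at most $C_1r$ sites containing $0$. By independence, when $D$ is large its probability is at most
$$
C^{C_1r}\,e^{-C_2r/56}\Bigl(1+\sum_{\rho>D}e^{-C_2\rho/2}\Bigr)^{C_1r}.
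$$
This is at most $e^{-C_0r}/2$ for large $C_2$. Since $p_\om(\mathcal P)\le1$, we may discard this event too.

Now the cubes $Q(y_j,\rho_j)$ that are not poor have radii adding up to at least $r/28$. Their loops occupy disjoint time intervals. Erasing these loops leaves a path in $\mathcal P$ which visits each of their base points once, and $\ga$ is determined by that path and the loops. The loops of radius $\rho$ at the centre of a cube that is not poor have weight at most $C\rho^2e^{-\ep\rho}$. So the remaining tangled paths have weight at most
$$
p_\om(\mathcal P)\,e^{-\ep r/56}\Bigl(1+\sum_{\rho>D}C\rho^2e^{-\ep\rho/2}\Bigr)^{C_1r}.
$$
For large $D$ this is at most $e^{-cr}p_\om(\mathcal P)$. Take expectations.
\end{proof}

The next lemma turns estimates on the exponential scale into pointwise convergence.

\begin{lem}\label{identify}
Let $\Theta\subset\Sigma$ be compact, $D$ fixed and $r_n\to\infty$. Let $u_n$ be positive superharmonic functions with $u_n(o)=1$ such that

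{\rm(i)} $u_n(0,x)\le\exp\bigl(\max_{\theta\in\Theta}\theta\cdot x+o(r_n)\bigr)$ uniformly for $|x|\le r_n$;

{\rm(ii)} with probability tending to $1$, the $u_n$-process from $o$ reaches distance $r_n$, and at half or more of the times $\sigma_1,\dots,\sigma_{r_n}$ all lit lamps are within distance $D$ of the lamplighter.

If $\Theta=\{\theta\}$, then $\kappa_\theta$ has mass $1$. If $\kappa_\theta$ has mass $1$ for all $\theta\in\Theta$, then every limit point of $(u_n)$ has the form $\int h_\theta\,dm(\theta)$ for a probability measure $m$ on $\Theta$.
\end{lem}

\begin{proof}
From a state as in (ii), the process reaches a clean state within a bounded number of steps with probability bounded below. So there is $c>0$ such that, with $N=\lfloor cr_n\rfloor$, the following event $E$ has probability tending to $1$: there are at least $N$ returns to clean states, and the $N$-th one occurs in $Q(0,r_n)$.

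Let $Y_1,\dots,Y_N$ be the displacements between these returns. For $x=y_1+\dots+y_N\in Q(0,r_n)$,
$$
\Pr[Y_1=y_1,\dots,Y_N=y_N]=u_n(0,x)\prod_i\kappa(y_i)\le e^{o(N)}\prod_i\kappa_{\theta_x}(y_i),
$$
where $\theta_x\in\Theta$ maximizes $\theta\cdot x$. Summing gives the first assertion.

There are only polynomially many $x$. So Hoeffding's inequality shows, for each fixed $y$, that the frequency of $y$ among the $Y_i$ differs from $\kappa_{\theta_x}(y)$ by a quantity tending to $0$ in probability; here $x=\sum_iY_i$. On $E$, the law of $(Y_i)$ is exchangeable. Therefore
$$
\kappa(y)\,u_n(0,y)=\Pr[Y_1=y]=\int\kappa_\theta(y)\,dm_n(\theta)+o(1),
$$
where $m_n$ is the law of $\theta_x$ given $E$. A limit point $u$ is thus superharmonic with $u(0,y)=\int e^{\theta\cdot y}\,dm(\theta)$ for some $m$. Then $u-\int h_\theta\,dm$ is non-negative, superharmonic and zero at $o$, so it vanishes.
\end{proof}

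\begin{thm}\label{sphere-thm}
For each $\theta\in\Sigma$, the function $h_\theta$ is minimal harmonic, with limit configuration $0$. The map $\theta\mapsto h_\theta$ is continuous and injective. If $z\to\infty$ with $\theta\cdot z/\tau(z)\to1$, then $K(\cdot,(0,z))\to h_\theta$.
\end{thm}

\begin{proof}
Put $u=K(\cdot,(0,z))$, $L=\tau(z)$ and $B=\{x:\tau(x)<L\}$. Let $r=\lfloor cL\rfloor$, with $c$ so small that $Q(0,4r)\subset B$. We check the hypotheses of Lemma \ref{identify} with $\Theta=\{\theta\}$. Condition (i) follows from (\ref{norm}) and $\tau(z-x)\ge\theta\cdot(z-x)$.

The path of the $u$-process has law $w(\ga)/G(z)$ on the paths from $0$ to $z$. Cut it when it first leaves $B$. The first parts form the set $\mathcal P$ of Lemma \ref{cut}, and $w(\mathcal P)\le L^Ce^{-L}$. The continuations of a given first part have weight at most $G^B_\om(z)$. Those that visit $Q(0,r)$ have weight at most $G^B_\om(z)\max_{|y|=2r}U_r(y)$.

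By (\ref{returns}), (\ref{extra}) and Lemma \ref{cut}, the paths with a tangled first part or a later visit to $Q(0,r)$ contribute at most $L^C(e^{-L-c'r}+e^{-2L})=o(G(z))$. For all other paths, at least half of $\sigma_1,\dots,\sigma_r$ are $D$-cut times of the whole path. A lamp that is lit at such a time has been visited before and must be visited again. This gives (ii). Hence $h_\theta$ is harmonic and $u\to h_\theta$.

The $h_\theta$-process visits clean states infinitely often. So does the $h$-process for any positive harmonic $h\le h_\theta$, whence $h(g)=\mathrm E_g[h(Z_T);T<\infty]$. Moreover $h(0,x)e^{-\theta\cdot x}$ is a bounded $\kappa_\theta$-harmonic function on $\Z^d$, and is constant by the Choquet--Deny theorem. So $h_\theta$ is minimal, and its limit configuration must be $0$.

Injectivity is clear. If $\theta_n\to\theta$, any limit point of $h_{\theta_n}$ is harmonic and agrees with $h_\theta$ on the clean states. It therefore dominates $h_\theta$, and equals it.
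\end{proof}

The last assertion of the theorem shows that for each $v\ne0$ there is exactly one $\theta(v)\in\Sigma$ with $\theta(v)\cdot v=\tau(v)$. By compactness, $\theta(v)$ is continuous in $v$.

For finitely supported $\xi$, the map
\begin{equation}\label{translate}
(T_\xi h)(\eta,x)=h(\eta-\xi,x)/h(-\xi,0)
\end{equation}
is a homeomorphism of $\BB$ that takes segments onto segments. We put $h_{\xi,\theta}=T_\xi h_\theta$. This function is minimal, and it is the limit of $K(\cdot,(\xi,z))$ for $z$ as in the theorem.

\section{A ring of islands}\label{islands}

By \emph{the plane} we mean the span of $e_1$ and $e_2$. Its intersection with $\Sigma$ is a closed curve $\Sigma_0$.

\begin{pro}\label{ring}
Let $k\ge3$, and let $\theta_1,\dots,\theta_k\in\Sigma_0$ be distinct and in counterclockwise order. Let $\pi$ be the identity of $\{1,\dots,k\}$ or a transposition of two consecutive numbers. Let $\ph_1,\dots,\ph_k\in\Sigma_0$ point, in counterclockwise order, to the vertices of a regular $k$-gon centred at $0$. For every $\ep>0$ there is a finitely supported configuration $\zeta$ such that

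{\rm(a)} $\|h_{\zeta,\ph_j}-h_{\theta_{\pi(j)}}\|<\ep$ for all $j$;

{\rm(b)} for every $\ph$ on the arc from $\ph_1$ to $\ph_2$, the function $h_{\zeta,\ph}$ is within $\ep$ of the segment $[h_{\theta_{\pi(1)}},h_{\theta_{\pi(2)}}]$.
\end{pro}

The proof fills this section. We treat (a) and (b) together, putting $J=\{j\}$ and $\ph=\ph_j$ in case (a), and $J=\{1,2\}$ in case (b). The configuration will not depend on $\ph$, and all estimates will be uniform in $\ph$.

\begin{imp}\label{figure} {\bf The figure.}
Let $\mathbb B\subset\R^d$ be the closed unit ball of $\tau$. Choose $v_i$ with $\tau(v_i)=\theta_i\cdot v_i=1$. After projecting, we may take $v_i$ in the plane. As $\theta(v_i)=\theta_i$, the points $v_i$ are distinct, and by convexity they are in counterclockwise order. Choose $\beta>0$ so that $\|h_\theta-h_{\theta_i}\|<\ep/2$ for all $\theta$ in
$$
\Theta_i=\{\theta(v):\tau(v)=1,\ |v-v_i|\le\beta\}.
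$$
Put $\Theta=\bigcup_{j\in J}\Theta_{\pi(j)}$.

Draw in the plane the boundary of a square, with sides parallel to the axes, that surrounds $\mathbb B$ without meeting it. This is the \emph{ring}. Divide it into $n$ arcs by \emph{cut points}, none of them a corner. Label the arcs counterclockwise in groups of three, going through $1,\dots,k$ in order.
\begin{itemize}
\item An index $i$ fixed by $\pi$ gets an unlabelled arc, then an arc called \emph{entrance $i$}, then an arc called \emph{exit $i$}.
\item The transposed pair $j,j+1$ gets an unlabelled arc, then an arc which is both entrance $j$ and exit $j$, then an arc which is both entrance $j+1$ and exit $j+1$.
\end{itemize}
Thus \emph{exactly one of the two neighbours of exit $j$ is an entrance, namely entrance $\pi(j)$.}

To entrance $i$ attach a polygonal arm inside the ring which ends at $v_i$ and otherwise misses $\mathbb B$. To exit $j$ attach a polygonal arm outside the ring which ends with a long radial segment in the direction of $\ph_j$. The tips of the latter arms are at equal Euclidean distance from $0$. Since the cyclic orders agree, the arms can be drawn disjointly and away from the cut points. The arcs with their arms are the \emph{islands} $I_1,\dots,I_n$.

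Let $H=H(\ph)\ge1$ be the maximum of $\ph\cdot v$ on the figure. If the radial segments are long enough, $H$ is attained at the tip of an exit $j\in J$. Moreover, there is then $\beta'>0$ such that $\ph\cdot v\le H-\beta'$ on the ring and on all islands other than the exits $j\in J$. Choose $R$ with $|v|\le R-1$ on the figure and on $\mathbb B$.
\end{imp}

\begin{imp}\label{constants} {\bf The constants.}
First choose $b\in(0,1/10)$ so small that the following hold.
\begin{itemize}
\item[(G1)] The cubes of radius $5b$ about the cut points are disjoint, miss $\mathbb B$, and meet the figure only in a straight piece of the ring.
\item[(G2)] Two points of different islands at distance at most $2b$ lie within $2b$ of a cut point, on opposite sides of it.
\item[(G3)] If $\tau(v)=1$ and $v$ is within $2b$ of an island, then that island is an entrance $i$, and $|v-v_i|\le\beta$.
\item[(G4)] $\tau(v)\le\min\{1/4,\beta'/2\}$ whenever $|v|\le5b$.
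\end{itemize}
Let $C_1=4+\max_{|v|\le2R}\tau(v)$. By (\ref{extra}) there is $\ep_1>0$ with
$$
\PP\bigl[U_{\lfloor bL\rfloor}(y)>e^{-\ep_1L}\bigr]\le e^{-C_1L}\quad\text{for large }L.
$$
Next choose $\ell\in(0,b)$ so that
$$
\lambda:=(n-1)\,\ell\,\tau(e_1)\le\min\{1,\ \ep_1/2,\ \beta'/4\}.
$$
Remove from the ring an open segment of length $\ell$, a \emph{gap}, centred at each cut point. From now on the islands are the shortened ones; their mutual distances are at least $\ell$. Choose $\ep_2>0$ like $\ep_1$, but for the radius $\lfloor\ell L/2\rfloor$. Put
$$
c_1=\min\{1,\ \ep_2,\ \ep_1/2,\ \beta'/4\},\qquad\Lambda=H-1-\lambda\ge-1.
$$
Finally let $r=\lfloor c_2L\rfloor$, where $c_2>0$ is so small that $\tau\le c_1L/2$ on $Q(0,r)$.

We now fix a small $\de>0$ and let $L\to\infty$. Constants $C$ may depend on $\de$, but the constants in $O(\de)$, and those chosen above, do not. Factors $L^C$ and $e^{o(L)}$ are absorbed in $e^{O(\de)L}$.
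\end{imp}

\begin{imp}\label{lamps} {\bf The lamps.}
Tile $\Z^d$ with cubes of side $s=\lfloor\de L\rfloor$. Let $A_a$ be the union of the tiles that meet the open $s$-neighbourhood of $LI_a$. It consists of boundedly many tiles, connected through faces. Let $N_a$ be the set of sites within distance $6s$ of $LI_a$. Put $A=\bigcup_aA_a$ and $N=\bigcup_aN_a$, and let $\zeta$ be $1$ on $A$ and $0$ elsewhere. Define
$$
B=\{y:\tau(y)<(1-C_2\de)L\},\qquad V=\{y\in Q(0,RL):\ph\cdot y\le(H+C_2\de)L\}.
$$
Here $C_2$ is independent of $\de$, and so large that $N$ and its neighbours lie in $V\setminus B$. Note that $Q(0,r)\subset B\subset V$.

By Theorem \ref{sphere-thm}, we can choose $z\notin Q(0,2RL)$ so that $u=K(\cdot,(\zeta,z))$ satisfies $\|u-h_{\zeta,\ph}\|\le1/L$, and
\begin{equation}\label{far}
\tfrac12e^{\ph\cdot y}\le G(z-y)/G(z)\le2e^{\ph\cdot y}\quad\text{for }y\in Q(0,2RL).
\end{equation}
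For the rest of the section we remove all traps from $A$. By (\ref{green}), $u(0,x)=W(x)/W(0)$, where
$$
W(x)=q^{|A|}\,\frac{G((0,x),(\zeta,z))}{G(z)}=\frac1{G(z)}\,\EE\sum_{\ga:\,x\to z,\ M(\ga)\supset A}p_\om(\ga).
$$
\end{imp}

The cost of lighting the islands is far larger than the cost of travelling between them. We shall not compute it. What matters is that it hardly depends on the route.

For $S\subset A_a$ and $y\in A_a$, let $f_a(S,y)$ be the probability of the following event: before being killed or leaving $N_a$, the walk from $y$ marks all of $S$ and is then at a site of $A_a$. Put $f_a(S)=\max_yf_a(S,y)$ and $Y=\prod_af_a(A_a)$. The factors of $Y$ are independent, and depend only on the traps in $N$.

\begin{lem}\label{cover}
For every $\om$ and all large $L$:

{\rm(a)} $f_a(S,y)\ge L^{-C}f_a(S\setminus\{y'\})$ for all $y,y'\in A_a$.

{\rm(b)} $f_a(A_a)\ge\exp(-L^{d-3/4})$.

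{\rm(c)} Consider all $m$-tuples of paths in $N_a$ that start and end in $A_a$, and whose marks and endpoints together cover $A_a$. The sum of the products of their weights is at most $L^{Cm}f_a(A_a)$.
\end{lem}

\begin{proof}
(a) By (\ref{srw})(a), with probability at least $L^{-C}$ the walk goes to $y'$, marks it, and goes on to any prescribed site of $A_a$, all without leaving $A_a$. Further marks on the way only help.

(b) Condition each step to stay in $A_a$. The resulting chain is reversible, with stationary distribution comparable to the uniform one. Effective resistances in $A_a$ are $O(\log L)$, so expected hitting times are $O(L^d\log L)$ by the commute time identity. Run the stationary chain for $t=\lfloor L^d\log^3L\rfloor$ steps. It marks every site with probability tending to $1$, and it makes on average at most $Ct/L$ visits to the boundary of $A_a$. So with probability at least $1/2$ it marks every site and makes at most $4Ct/L$ such visits. Undoing the conditioning costs at most a factor $2d$ for each of them.

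(c) Let $T'$ be the exit time of $(X_n)$ from $N_a$, and $E$ the event that defines $f_a(S,y)$. Sum over all paths $\ga$ in $N_a$ from $y$ to $A_a$, writing $y_\ga$ for the endpoint. The Markov property gives
$$
\sum_\ga p_\om(\ga)\,f_a\bigl(S\setminus M(\ga),y_\ga\bigr)\le\mathrm E_y[T';E]\le L^{d+3}f_a(S)+\mathrm E_y[T';T'>L^{d+3}].
$$
The last term is at most $f_a(S)$, by (\ref{srw})(a) and (b) of this lemma. Using (a) and summing over $y$, we get
$$
\sum_\ga p_\om(\ga)\,f_a\bigl(S\setminus(M(\ga)\cup\{y_\ga\})\bigr)\le L^Cf_a(S).
$$
Iterate this $m$ times, and note that $f_a(\emptyset)=1$.
\end{proof}

\begin{lem}\label{lower}
$W(0)\ge\EE Y\cdot e^{(\Lambda-O(\de))L}$.
\end{lem}

\begin{proof}
Let $j\in J$ be an exit at whose tip $H$ is attained. The lamplighter goes from $0$ to $Lv_{\pi(j)}$, and then the long way round the ring from entrance $\pi(j)$ to exit $j$. He lights each island in turn, and finishes at a site $y$ nearest to the tip of the last one. We multiply the hitting probabilities $F$ between the successive states.

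By (\ref{norm}), the approach and the $n-1$ gaps contribute $e^{-(1+\lambda+O(\de))L}$. Lighting $A_a$, from any prescribed site of it to any other, has probability at least $q^{-|A_a|}L^{-C}\,\EE f_a(A_a)$. Indeed, use the paths that realize the event defining $f_a$ and then run inside $A_a$ until they first hit the prescribed site, and apply Lemma \ref{cover}(a). Finally, $G((\zeta,y),(\zeta,z))\ge e^{HL-C}G(z)$ by (\ref{far}).
\end{proof}

\begin{imp}\label{pieces} {\bf Cutting a path into pieces.}
Let $\ga$ run from $x\in Q(0,r)$ to $z$, with $M(\ga)\supset A$. Its \emph{first part} ends when it leaves $B$, at a site $y_0$. Its \emph{last part} begins at its last visit to $V$, at a site $y_1$. Between them lies the \emph{middle part}.

List the indices $a$ of the sets $N_a$ in the order in which the middle part visits them, suppressing immediate repetitions. This gives the \emph{itinerary} $a_0,\dots,a_t$, in which every index occurs. Cut the middle part at the first and last visit to $N_{a_i}$ in each of these $t+1$ sojourns. We obtain $t+1$ \emph{stays} and $t+2$ \emph{voyages}; of the latter, $t$ join different islands.

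Cut a stay at island $a$ further, at its first and last visits to $A_a$ and at both ends of each excursion from $A_a$ that leaves $N_a$. The resulting pieces that start and end in $A_a$ and remain in $N_a$ are \emph{inner}; they may have length $0$. All other pieces of the middle part, including the voyages, are \emph{links}. The marks and endpoints of the inner pieces cover $A$.

No interior site of a link lies in $A$. So by (\ref{srw})(c), the links of any one kind have weight at most $L^C$, even after summing over their endpoints. The same bound applies to the initial or final portions of links.

A link is \emph{costly} if it is a voyage between islands, or an excursion from $A_a$ that leaves $N_a$. A costly link passes through a site $y\in Q(0,RL)$ with $Q(y,s)\cap A=\emptyset$, and then moves distance $s$ from it. Put $\ep_L=\exp(-L^{1/(4d)})$, and let $\Omega_0$ be the event that $U_s(y)\le\ep_L$ for all such $y$. Lemma \ref{crossing}, with tiles of side $\lfloor L^{1-1/(2d)}\rfloor$, gives
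\begin{equation}\label{omega0}
\PP(\Omega_0^c)\le\exp(-L^{d-1/2}).
\end{equation}

On $\Omega_0$, costly links have weight at most $L^C\ep_L$. A middle part with $m$ costly links has at most $4m+5$ pieces, whose kinds and islands can be listed in at most $C^{m+1}$ ways. By Lemma \ref{cover}(c), all middle parts together have weight at most $\sum_mL^{C(m+1)}\ep_L^m\,Y\le L^CY$.

We shall also single out up to $n$ of the links and require them to belong to sets of paths with weights $x_1,x_2,\dots$ In the same sum, we then lose a factor $(4m+5)^n$ for their positions, and at most $n$ of the factors $\ep_L$. So on $\Omega_0$ these middle parts have weight at most
\begin{equation}\label{middle}
e^{o(L)}\,Y\,x_1x_2\cdots.
\end{equation}
For the last part we ignore the traps in $V$. What remains depends only on the traps outside $V$, and by (\ref{far}) its expected weight is at most
\begin{equation}\label{last}
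q\,G(z-y_1)\le2q\,e^{\ph\cdot y_1}G(z).
\end{equation}
\end{imp}

Let $\Omega_1$ be the following event. For every $y\in Q(0,RL)$, the paths from $y$ that avoid $N$ and stop at distance $\lfloor bL\rfloor$ have weight at most $e^{-\ep_1L}$, and those that avoid $N$ and stop at distance $\lfloor\ell L/2\rfloor$ have weight at most $e^{-\ep_2L}$. This event depends only on the traps in $Q(0,2RL)\setminus N$, and $\PP(\Omega_1^c)\le L^Ce^{-C_1L}$.

\begin{lem}\label{exceptional}
For $x\in Q(0,r)$, the complement of $\Omega_0\cap\Omega_1$ contributes at most $\EE Y\cdot e^{(\Lambda-1)L}$ to $W(x)$.
\end{lem}

\begin{proof}
Let $\rho$ be the least integer such that $Q(0,\rho)\setminus Q(0,2RL)$ contains a trap. It is independent of $\Omega_0$. Cut the path at its last visit $y$ to $Q(0,\rho)$. The portion before the cut has weight at most $\rho^C$, by (\ref{srw})(c). Given the traps in $Q(0,\rho)$, the rest has expected weight at most $qG(z-y)\le e^{C\rho}G(z)$. Each layer of $Q(0,\rho)\setminus Q(0,2RL)$ has at least $L$ sites, so $\EE\,e^{C\rho}\le e^{C'L}$. Thus $\Omega_0^c$ contributes at most $e^{CL}\PP(\Omega_0^c)$. This is negligible by (\ref{omega0}) and Lemma \ref{cover}(b).

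On $\Omega_0\setminus\Omega_1$, use (\ref{pieces}) with $Q(0,2RL)$ in the place of $V$. The first parts have weight at most $1$ and the middle parts at most $L^CY$. Now $Y$, $\Omega_1$ and the bound for the last part are independent. The contribution is therefore at most $L^C\,\EE Y\,e^{-C_1L}e^{(C_1-4)L}$, and $\Lambda\ge-1$.
\end{proof}

A \emph{trip} is a maximal stretch of the middle part that avoids $N$. It lies within a single link. It is \emph{long} if it reaches distance $\lfloor bL\rfloor$ from its starting site. We call $\ga$ \emph{regular} if it has no long trip, $t=n-1$, and $a_t$ is an exit $j\in J$.

\begin{lem}\label{upper}
Let $\mathcal Q$ be a set of first parts starting at $x\in Q(0,r)$. On $\Omega_0\cap\Omega_1$, the paths with first part in $\mathcal Q$ contribute to $W(x)$ at most
$$
w(\mathcal Q)\,\EE Y\,e^{(H-\lambda+O(\de))L}.
$$
The irregular ones contribute at most $e^{-c_1L}$ times this bound. Every regular path has $\theta(y_0)\in\Theta$, and avoids $Q(0,r)$ after its first part.
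\end{lem}

\begin{proof}
We use (\ref{middle}) and (\ref{last}). The bounds for the three parts depend on the traps in the disjoint sets $B$, $V\setminus B$ and $\Z^d\setminus V$, so their expectations multiply. We always have $\ph\cdot y_1\le(H+O(\de))L$.

\emph{Case 1: there is a long trip.} On $\Omega_1$, links containing one have weight at most $L^Ce^{-\ep_1L}$. We get the exponent $H-\ep_1\le H-\lambda-c_1$.

\emph{Case 2: there is no long trip, and $a_t$ is not an exit $j\in J$.} Then $y_1$ is within $2bL$ of $LI_{a_t}$, so $\ph\cdot y_1\le(H-\beta'/2)L$ by (G4). We get the exponent $H-\beta'/2\le H-\lambda-c_1$.

\emph{Case 3: all other paths.} By (G2), each voyage between islands joins two neighbours on the ring, and stays within $4bL$ of $Lp$, where $p$ is their common cut point. Let $S_p$ be the slab of those sites within $4bL$ of $Lp$ whose coordinate along the ring differs from that of $Lp$ by at most $(\ell/2-7\de)L$. The slabs are disjoint and lie in $V\setminus(B\cup N)$, by (G1) and (G4).

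The voyage contains a path inside $S_p$ from one face to the opposite one. Let $\Xi_p$ be the weight of all such paths. The voyages across this gap then have weight at most $L^C\Xi_p$. Since $\tau(v)\ge|v|\,\tau(e_1)$, we get from (\ref{norm})
$$
\EE\,\Xi_p\le e^{-(\ell\tau(e_1)-O(\de))L}.
$$
The $\Xi_p$ and $Y$ are independent. The itinerary is a walk on a cycle that visits all $n$ vertices, so it crosses at least $n-1$ different gaps. Singling out one voyage for each of $n-1$ gaps gives the exponent $H-\lambda$. If $t\ge n$, single out one more voyage between islands. It moves distance $\lfloor\ell L/2\rfloor$ outside $N$, and so gives a further factor $L^Ce^{-\ep_2L}$ on $\Omega_1$. This proves both bounds.

If $\ga$ is regular, its itinerary is a Hamiltonian path of the cycle. So $a_0$ is a neighbour of $a_t$, which is exit $j$ for some $j\in J$. The trip from $y_0$ is not long, so $y_0/\tau(y_0)$ is within $2b$ of $I_{a_0}$. By (G3), $a_0$ is an entrance. By (\ref{figure}) it is entrance $\pi(j)$, and thus $\theta(y_0)\in\Theta_{\pi(j)}$.

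Finally, the middle part stays within $2bL$ of the islands $LI_a$. There $\tau\ge3L/4$ by (G4), while $\tau\le L/2$ on $Q(0,r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ring}]
We check the hypotheses of Lemma \ref{identify} for $u$. For the first parts from $x$ to $y_0$, the sum of $w$ is at most
$$
G(y_0-x)\le Ce^{-\tau(y_0-x)}\le C\exp\bigl(-(1-C_2\de)L+\theta(y_0)\cdot x\bigr).
$$
On $Q(0,r)$ we have $|\theta\cdot x|\le c_1L/2$ for all $\theta\in\Sigma$. So Lemmas \ref{lower}, \ref{exceptional} and \ref{upper} give
$$
u(0,x)=W(x)/W(0)\le\exp\Bigl(\max_{\theta\in\Theta}\theta\cdot x+O(\de)L\Bigr)\quad\text{for }x\in Q(0,r).
$$

The same lemmas show that the path of the $u$-process from $o$ is irregular with probability at most $e^{(-c_1+O(\de))L}$. Apply Lemma \ref{cut} with $C_0=3/c_2$; its constants $D$ and $c$ do not depend on $\de$. Together with Lemma \ref{upper}, it shows that the first part is tangled with probability at most $e^{O(\de)L}(e^{-cr}+e^{-L})$. Both probabilities tend to $0$ when $\de$ is small.

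On the remaining paths, at least half of $\sigma_1,\dots,\sigma_r$ are $D$-cut times of the whole path. A lamp that is lit at such a time lies in $Q(0,r)$, where $\zeta=0$, so it must be visited again. It is therefore within distance $D$ of the lamplighter.

Now let $\de\to0$ and $L\to\infty$, the latter fast enough for all the above estimates to hold. Along any such sequence, and for any choice of $\ph$ with the given $J$, Lemma \ref{identify} applies. Every limit point of $u$, and hence of $h_{\zeta,\ph}$, is an average of functions $h_\theta$ with $\theta\in\Theta$. Such an average is within $\ep/2$ of the convex hull of $\{h_{\theta_{\pi(j)}}:j\in J\}$. So the configurations $\zeta$ far enough along the sequence satisfy (a) and (b).
\end{proof}

\section{Construction of the Poulsen face}\label{proof}

A \emph{necklace} of length $k\ge3$ is a tuple $(h_{\xi,\theta_1},\dots,h_{\xi,\theta_k})$, where $\xi$ is finitely supported and the $\theta_i\in\Sigma_0$ are distinct and in counterclockwise order. Let $\NN_k$ be the closure of the set of necklaces in $\BB^k$.

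\begin{lem}\label{necklace}
Let $\Delta$ be the convex hull of a necklace, and let $\ep>0$. There is a necklace whose set of entries is within Hausdorff distance $\ep$ of $\Delta$.
\end{lem}

\begin{proof}
We have $T_\xi h_{\zeta,\ph}=h_{\xi+\zeta,\ph}$. So by (\ref{translate}), Proposition \ref{ring} applies to every necklace. Part (a) shows that exchanging two consecutive entries of a necklace gives an element of $\NN_k$. Hence $\NN_k$ is invariant under all permutations.

Next take $\pi$ to be the identity, and let $(h_1,\dots,h_k)$ be a necklace. As $\ph$ moves from $\ph_1$ to $\ph_2$, the function $h_{\xi+\zeta,\ph}$ moves continuously from near $h_1$ to near $h_2$, and it stays near the segment $[h_1,h_2]$. It therefore passes near any given point $h$ of that segment. Thus $(h_1,h,h_2,\dots,h_k)\in\NN_{k+1}$. By continuity, this remains true for all elements of $\NN_k$.

So we may repeatedly adjoin a convex combination of any two entries, and remain in $\bigcup_k\NN_k$. In finitely many such steps we reach an $\ep/2$-dense subset of $\Delta$. Approximate the resulting tuple by a necklace.
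\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We construct necklaces with sets of entries $E_n$, and numbers $\ep_n>0$ with $\ep_{n+1}\le\ep_n/2$. The convex hull $\Delta_n$ of $E_n$ is a closed face of $\BB$, because $\BB$ is a simplex and $E_n$ is a finite set of extreme points.

Start with $E_1=\{h_{\theta_1},h_{\theta_2},h_{\theta_3}\}$. Its convex hull does not contain the constant function $\mathbf 1$. Given $E_n$, choose $\ep_n$ so small that the following hold.
\begin{itemize}
\item[(1)] If $h',h''\in\BB$ and $t\in[1/n,1]$, and $th'+(1-t)h''$ is within $2\ep_n$ of $\Delta_n$, then $h'$ is within $1/n$ of $\Delta_n$.
\item[(2)] Every probability measure on $\BB$ whose barycentre is within $2\ep_n$ of some $h\in E_n$ charges the ball of radius $1/n$ about $h$.
\end{itemize}
Both are possible by compactness. For (1) we use that $\Delta_n$ is a face. For (2) we use that an extreme point is the barycentre of no probability measure other than its point mass. Then use Lemma \ref{necklace} to choose $E_{n+1}$ within Hausdorff distance $\ep_n$ of $\Delta_n$.

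The sets $\Delta_n$ converge in the Hausdorff metric to a compact convex set $\Delta$, whose distance from $\Delta_n$ is at most $2\ep_n$. If $\ep_1$ is small, $\Delta$ has more than one point and does not contain $\mathbf 1$. By (1), $\Delta$ is a face of $\BB$. So it is a simplex, and its extreme points are minimal harmonic functions.

Each $h\in E_n$ is within $2\ep_n$ of a point of $\Delta$, which is the barycentre of a measure on the extreme points of $\Delta$. By (2), one of these extreme points is within $1/n$ of $h$. Since $E_n\to\Delta$ in the Hausdorff metric, the extreme points are dense. Thus $\Delta$ is a Poulsen simplex.

Its extreme points form a connected space, by \cite{LOS}. By Proposition \ref{limit}, the limit configuration is a continuous map from that space into the totally disconnected space $\Z_q^{\Z^d}$. It therefore has a single value $\xi$. The $h$-process of any $h\in\Delta$ is a mixture of the processes of the extreme points, and so it has limit configuration $\xi$ as well.
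\end{proof}

\section{Final remarks and questions}\label{final}

\begin{imp}
Applying the maps $T_\xi$, we can change finitely many lamps at will. So the configurations whose minimal harmonic functions contain a copy of $\ell^2$ are dense in $\Z_q^{\Z^d}$. For $d\ge3$ this contrasts with \cite{LP}, by which the limit configuration determines the minimal harmonic function almost everywhere with respect to harmonic measure.
\end{imp}

\begin{imp}
The hypothesis $d\ge2$ enters in two ways. One needs room to draw the ring. One also needs (\ref{extra}), which makes each additional crossing of the traps exponentially expensive. On $\Z$, a stretch that has been crossed once can be crossed again at polynomial cost. The group structure of $\Z_q$ plays no role, and any non-trivial finite lamp group will do.
\end{imp}

\begin{imp}
We have not shown that $\Delta$ contains \emph{all} functions of $\BB$ with limit configuration $\xi$. Can every metrizable Choquet simplex be realized as the full set of normalized harmonic functions with a given limit configuration? Which configurations occur as limits at all?
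\end{imp}

\begin{imp}
Our proof uses that lamps are reset uniformly, since this is what makes the trap representation possible. We expect Theorem \ref{main} to hold for every irreducible finite range random walk on $\Z_q\wr\Z^d$ with $d\ge2$, but this is not proved here.
\end{imp}

\end{document}
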